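\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb C}
\renewcommand{\P}{\mathbb P}
\newcommand{\M}{\mathcal M}
\newcommand{\kc}{\mathcal C}
\newcommand{\ke}{\mathcal E}
\newcommand{\kf}{\mathcal F}
\newcommand{\kh}{\mathcal H}
\newcommand{\kj}{\mathcal J}
\newcommand{\kk}{\mathcal K}
\newcommand{\kn}{\mathcal N}
\newcommand{\ko}{\mathcal O}
\newcommand{\wt}{\widetilde}
\newcommand{\tes}{\tau^{\mathrm{es}}}
\newcommand{\Vdi}{V_d^{\mathrm{irr}}}
\newcommand{\Vd}{\Vdi(S_1,\dots,S_r)}
\DeclareMathOperator{\res}{res}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[A sharp irreducibility bound for equisingular families]
{Rational two-forms, clusters and a sharp irreducibility bound for
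families of singular plane curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be the family of irreducible complex plane curves of degree $d$ whose
singular points have prescribed topological types $S_1,\dots,S_r$. We prove
that $V$, if non-empty, is irreducible, reduced and of the expected dimension
whenever $\sum(\mu(S_i)+2)\le d^2/4$, and that the constant $1/4$ cannot be
increased. If all local branches are smooth, it suffices that the strict
transform on the minimal embedded resolution has self-intersection at least
$d^2/2$. This constant is optimal too. The result strengthens, for topological
types, the irreducibility theorem of Greuel, Lossen and Shustin, whose
hypothesis is quadratic in the Milnor numbers.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection*{The problem and the known bounds}
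Denote by $V=\Vd$ the family of irreducible curves of degree $d$ in
$\P^2=\P^2(\C)$ with exactly $r$ singular points, of topological types
$S_1,\dots,S_r$. For nodal curves $V$ is irreducible by Harris' theorem
\cite{Ha}, but Zariski's sextics with six cusps show that this fails in
general. One therefore asks how many singularities, and how complicated ones,
can be imposed before irreducibility is lost.

After work of Shustin \cite{Sh96} and Barkats \cite{Ba}, Greuel, Lossen and
Shustin proved in \cite[Theorem 2]{GLS00} that $V$ is irreducible or empty if
\begin{equation}\label{old}
\tfrac{25}{2}\cdot\#(\text{nodes})+18\cdot\#(\text{cusps})
+\sum_{\tes(S_i)\ge3}\bigl(\tes(S_i)+2\bigr)^2<d^2
\end{equation}
and two further inequalities on the degrees of determinacy hold. Here $\tes$
is the codimension of the $\mu$-constant stratum, so that
$\mu/2\le\tes\le\mu$. We know of no better general criterion in the literature;
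see the survey \cite{GLS06}, and \cite{Ke} for conditions of the same shape on
other surfaces. The left-hand side of \eqref{old} is quadratic in the Milnor
numbers. By contrast, the classical necessary condition for $V\ne\emptyset$ is
the linear bound $\sum\mu(S_i)\le(d-1)^2$. The problem of closing this gap is
raised in \cite[Section 3.4]{GLS00}.

\subsection*{A sharp criterion for irreducibility and expected dimension}
We show that $V$ is empty, or irreducible, reduced and of the expected
dimension, as soon as
\begin{equation}\label{new}
\sum_{i=1}^r\bigl(\mu(S_i)+2\bigr)\le\frac{d^2}{4}.
\end{equation}
With any constant larger than $\frac14$, both the irreducibility and the
statement on the dimension become false.

Condition \eqref{new} is a special case of the condition
$\sum\beta(S_i)\le d^2/2$ of Theorem~\ref{main}. The invariant $\beta$ is
read off from the resolution. For a singularity with smooth branches it is the
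sum of the squared multiplicities at the points blown up. The constant
$\frac12$ is optimal even if only singularities of one fixed multiplicity
$m\ge2$ are allowed (Proposition~\ref{example}). For topological types,
\eqref{old} implies \eqref{new}.

\subsection*{Curves with nodes, cusps or ordinary singularities}
For $n$ nodes and $k$ cusps, and for ordinary points of multiplicities $m_i$,
the criterion reads
\[
8n+16k\le d^2,\qquad\text{respectively}\qquad \sum 2m_i^2\le d^2 .
\]
In \cite{GLS00} the weights of a node and a cusp are $\frac{25}2$ and $18$, and
an ordinary point of multiplicity $m\ge3$ has weight $\frac14m^2(m+1)^2$.

\subsection*{Principal approach}
As in \cite{Ba,GLS00}, we compare the superabundance $h^1$ of a
zero-dimensional scheme with the codimension of the set of positions in which
it occurs. We count the positions of all infinitely near points of the
resolution.

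By Reider's vector bundle method \cite{Re}, which was applied to equisingular
families in \cite{ChS,GLS97,Ke}, each class dual to $H^1$ is represented by a
rational two-form with poles along a curve of degree less than $d/2$. This
curve can be highly non-reduced, and then few of the infinitely near points
need lie on it. The main observation is that every free point on the polar
divisor of the form can nevertheless be counted. If it lies on the reduced
polar curve, its position is constrained. If not, moving it imposes a residue
condition on the form, and these conditions turn out to be independent. A
Clifford-type inequality, derived from the Castelnuovo function, completes the
count. Differentiating a family with respect to its assigned points is a
classical device, used for instance in \cite{AC,Xu}.

\subsection*{Distribution of the material}
Section~\ref{s1} introduces $\beta$ and proves an inequality valid at a very
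general point of every component of $V$. Section~\ref{s2} states the results
and shows that they are sharp. Sections~\ref{s3} and \ref{s4} contain the proof
of the main estimate.

\subsection*{Definitions and notations}
We assume $r\ge1$ and give $V$ the scheme structure of \cite{GL}. Locally, $V$
is cut out in $|\ko_{\P^2}(d)|$ by $\sum\tes(S_i)$ equations. Its
\emph{expected dimension} is $d(d+3)/2-\sum\tes(S_i)$, and it is
\emph{T-smooth} at $C$ if it is smooth of this dimension at $C$. An infinitely
near point is a \emph{satellite} if it lies on two exceptional curves, and
\emph{free} otherwise. In particular, points of $\P^2$ are free. A point
\emph{lies on} a plane curve if it lies on its strict transform. We write $H$
for the class of a line and $x_+=\max\{x,0\}$.

\section{Clusters and zero-dimensional schemes}\label{s1}

\subsection{The invariant $\beta$}
Let $(C,z)$ be a reduced singular germ of topological type $S$ with $b$
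branches. Its \emph{essential points} are $z$ and the other centres of the
minimal sequence of blow-ups after which the strict transform is smooth and the
total transform has normal crossings. Let $m_q$ be the multiplicity of the
strict transform at $q$, and let $E_q$ be the total transform of the
exceptional curve of $q$.

\begin{definition}
Put $\sigma=\sigma(S)=m_z-b$ and, summing over the essential points,
\[
\beta(S)=\sum_q m_q^2+
\begin{cases}0&\text{if }\sigma=0,\\ \sigma^2-\sigma+2&\text{if }\sigma>0.
\end{cases}
\]
\end{definition}

Thus $\beta(A_{2l-1})=4l$, $\beta(A_{2l})=4l+4$, and $\beta=m^2$ for an
ordinary $m$-fold point.

\begin{lemma}\label{beta}
\textup{(a)} The multiplicities at the satellite points on $(C,z)$ add up to
$\sigma$.

\textup{(b)} At most $\sigma+\min\{\sigma,b\}$ essential points have $m_q=1$.

\textup{(c)} $\sum m_q^2+\max\{2\sigma,\sigma^2-\sigma\}\le\beta(S)\le
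2(\mu(S)+2)$.
\end{lemma}

\begin{proof}
(a) The reduced exceptional divisor is $E_z-\sum_{q\text{ satellite}}E_q$, and
it meets the strict transform transversally in $b$ points.

(b) At a free essential point with $m_q=1$ the strict transform is tangent to
the exceptional curve. So the next point is a satellite, and each branch
carries at most one such free point. By (a) there are at most $\sigma$
satellites.

(c) The first inequality is clear. Since $\mu=\sum m_q(m_q-1)-b+1$,
\[
2(\mu+2)-\sum m_q^2=\sum m_q(m_q-2)+6-2b .
\]
For $\sigma=0$ this is at least $b(b-2)+6-2b>0$. For $\sigma>0$ it is, by (b),
at least
\[
(\sigma+b)(\sigma+b-3)+6-2b=\sigma^2-\sigma+2+(b-1)(2\sigma+b-4),
\]
and the last product is non-negative.
\end{proof}

\subsection{The variety of clusters}
Fix $S_1,\dots,S_r$ and label their essential points. Let $\M$ be the variety
of labelled clusters $\kk$ in $\P^2$ with $r$ distinct origins $z_1,\dots,z_r$
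and with the same proximity relations. An origin moves in the plane, any other
free point moves on an exceptional line, and a satellite is determined by its
predecessors. Accordingly, $\M$ is smooth, irreducible and rational, of
dimension $r+\#\{\text{free points}\}$. The germs going through $\kk$ with
virtual multiplicities $m_q$ define a zero-dimensional scheme $X=X(\kk)$ of
degree $\sum_q\binom{m_q+1}2$, and these schemes form a flat family over $\M$.
For these facts see \cite[Sections 3 and 5]{KP11}, and also
\cite[Sections 1.2, 1.3]{GLS00}. By \cite[Section 3]{KP99},
\begin{equation}\label{tes}
\sum\tes(S_i)=\deg X-\dim\M .
\end{equation}

The pairs $(\kk,C)$ with $X(\kk)\subset C$ form the zero scheme $I$ of a section
of a vector bundle of rank $\deg X$ on $\M\times|\ko_{\P^2}(d)|$. Let
$\pi:Y\to\P^2$ be the blow-up of $\kk$. Let $\wt V\subset I$ be the open subset
where $\wt C=\pi^*C-\sum m_qE_q$ is a smooth irreducible curve meeting the
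reduced exceptional divisor transversally at smooth points. This says exactly
that $C\in V$ and that $\kk$ is its cluster of essential points. Hence
$\wt V\to V$ is surjective with finite fibres, and every component $W$ of
$\wt V$ satisfies
\begin{equation}\label{lower}
\dim W\ge\dim\M+\tfrac12d(d+3)-\deg X .
\end{equation}
For $(\kk,C)\in\wt V$ the scheme $X(\kk)$ is the singularity scheme $X^s(C)$ of
\cite{GLS00}. It contains the scheme defined by the equisingularity ideals.
So $H^1(\kj_X(d))=0$ implies that $V$ is T-smooth at $C$
\cite[Proposition 1.1(c)]{GLS00}.

\subsection{Geometrical meaning of $H^1$}
Let $(\kk,C)\in\wt V$. We have $\pi_*\ko_Y(\wt C)=\kj_X(d)$, and
$R^1\pi_*\ko_Y(\wt C)=0$ because the Euler characteristics agree. As $Y$ is
rational, $H^1(\kj_X(d))$ is therefore dual to
\[
\kh:=H^0\bigl(\wt C,K_Y|_{\wt C}\bigr)\cong H^1\bigl(Y,K_Y-\wt C\bigr).
\]
We need an explicit pairing. Let $F$ be the equation of $C$, and let $f$ be its
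germ at $z_i$ in a trivialization of $\ko(d)$. For $s\in\kh$ the relation
$s=df\wedge(s/df)$ defines a meromorphic differential $s/df$ on the branches of
$(C,z_i)$. For $g\in\ko_{\P^2,z_i}$ let $\langle s,g\rangle$ be the sum of the
residues of $g\,s/df$ on these branches.

\begin{lemma}\label{pairing}
This pairing identifies $\kh$ with the dual of the cokernel of
$H^0(\ko_{\P^2}(d))\to H^0(\ko_X(d))$.
\end{lemma}

\begin{proof}
If $g$ lies in the ideal of $X$, it vanishes along each exceptional curve at
least to the same order as $f$, so $g\,s/df$ is holomorphic on $\wt C$. Global
forms of degree $d$ are annihilated by the residue theorem. If $s$ annihilates
all germs, then $s/dF$ is a section of $\omega_C(-d)=\ko_C(-3)$ by Rosenlicht's
description of the dualizing sheaf, and so $s=0$. Both spaces have dimension
$h^1(\kj_X(d))$.
\end{proof}

For $q\in\kk$ let $Y_q$ be the surface obtained by blowing up the predecessors
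of $q$.

\begin{definition}
A \emph{motion} is a pair $(q,\xi)$, where $q\in\kk$ is free and $\xi$ is a
germ of a holomorphic vector field at $q\in Y_q$, tangent to the exceptional
curve through $q$ if there is one. Put
\[
\lambda_{q,\xi}(s)=\sum\res\,(\iota_\xi s),
\]
where $\iota_\xi$ is contraction and the sum is over the branches of $C$
through $q$. The motion \emph{preserves} a reduced plane curve $A$ if $q$ does
not lie on $A$, or if $q$ is an origin at which $A$ is smooth and $\xi$ is
tangent to $A$. Let $\kh(A)\subset\kh$ be the common kernel of the
$\lambda_{q,\xi}$ for all motions preserving $A$.
\end{definition}

If $A'\subset A$, then $\kh(A')\subset\kh(A)$. Let $A_i$ be the components of
$A$, of degrees $k_i$, and let $g_i$ be the arithmetic genus of the strict
transform $\wt A_i\subset Y$. Put $\theta_i=3k_i+g_i-1$ and
\begin{align*}
\varphi(A)&=\#\{\text{free points of $\kk$ on }A\}
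+\#\{j: A\text{ is singular at }z_j\},\\
c(A)&=\varphi(A)-\textstyle\sum_i\theta_i .
\end{align*}

\begin{proposition}\label{general}
Let $(\kk,C)$ be a very general point of a component $W$ of $\wt V$. Then every
reduced plane curve $A$ satisfies
\begin{equation}\label{gen}
c(A)+\sum_i\dim|\wt A_i|\le\dim\kh(A).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1.} Let $\M_A\subset\M$ be the set of clusters at whose points $A$
has the same multiplicities as at the points of $\kk$. Near $\kk$ it is smooth
of codimension $\varphi(A)$. Indeed, an origin at a singular point of $A$ is
fixed, an origin at a smooth point moves along $A$, the other points on $A$ are
determined by their predecessors, and the remaining free points are
unrestricted.

Let $(q,\xi)$ preserve $A$. On $Y_q$, apply the flow of $\xi$ to the branches of
$C$ through $q$ and to the points of $\kk$ equal or infinitely near to $q$.
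Leave all other branches and points fixed. This gives an arc $\kk_t$ in $\M_A$.
Projecting the branches to the plane, we get a holomorphic family of germs
$f_t$ in the ideal of $X(\kk_t)$, with $f_0=f$. The section defining $I$ takes
the value $f-f_t$ at $(\kk_t,C)$, so its derivative along the arc is the class
of $-\dot f$. Now $-\dot f=\xi(f)$ on the moving branches and $\dot f=0$ on the
others. Hence $\langle s,-\dot f\rangle=\lambda_{q,\xi}(s)$.

By Lemma~\ref{pairing}, the differential of the section, restricted to
$\M_A\times|\ko(d)|$, thus has a cokernel of dimension at most $\dim\kh(A)$.
So $I_A=I\cap(\M_A\times|\ko(d)|)$ satisfies
\begin{equation}\label{upper}
\dim_{(\kk,C)}I_A\le\dim\M-\varphi(A)+\tfrac12d(d+3)-\deg X+\dim\kh(A).
\end{equation}

\emph{Step 2.} As $(\kk,C)$ is very general, $h^0(Y,kH-\sum a_qE_q)$ is
constant near $(\kk,C)$ on $W$ for each of the countably many classes. So the
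systems $|\wt A_i|$ form projective bundles over a neighbourhood of $(\kk,C)$.
Let $W'$ be the open subset of their fibre product where all members are
reduced and irreducible. It is irreducible, of dimension
$\dim W+\sum\dim|\wt A_i|$.

Map $W'$ to $\prod_i|\ko_{\P^2}(k_i)|$. A family of irreducible plane curves of
degree $k$ and geometric genus at most $g$ has dimension at most $3k+g-1$
\cite{Za,Ha}. Hence the image has dimension at most $\sum\theta_i$. The fibre
over $(A_i)_i$ injects into $I_A$, and therefore
\[
\dim_{(\kk,C)}I_A\ge\dim W+\sum\dim|\wt A_i|-\sum\theta_i .
\]
Together with \eqref{lower} and \eqref{upper} this gives \eqref{gen}.
\end{proof}

\begin{lemma}\label{cA}
If $A$ has degree $k$ and multiplicities $a_q$ at the points of $\kk$, then
$c(A)\ge\sum a_q-\frac12k(k+3)$.
\end{lemma}

\begin{proof}
The genus formula and $\wt A_i\cdot\wt A_j\ge0$ for $i\ne j$ give
$\sum\theta_i\le\frac12k(k+3)-\sum\binom{a_q}2$. It remains to see that
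$\varphi(A)+\sum\bigl(\binom{a_q}2-a_q\bigr)\ge0$. A free point on $A$
contributes at least $1+\binom{a_q}2-a_q\ge0$. Satellites on $A$ occur only
over an origin $z$ with $a_z\ge2$. By Lemma~\ref{beta}(a) they contribute at
least $1-a_z$ in total, while $z$ contributes $2+\binom{a_z}2-a_z\ge a_z-1$.
\end{proof}

\subsection{A Clifford-type inequality}

\begin{lemma}\label{clifford}
Let $X'$ be a subscheme of the intersection of two plane curves of degrees $e$
and $e-3$ without common component. Then
\[
2h^0(\kj_{X'}(e-3))\le e(e-3)+2-\deg X' .
\]
\end{lemma}

\begin{proof}
For $e=3$ the scheme is empty. Otherwise consider the Castelnuovo function
$\kc(j)=h^1(\kj_{X'}(j-1))-h^1(\kj_{X'}(j))$; see \cite[Section 1.5]{GLS00}.
Its values add up to $\deg X'$. It equals $j+1$ as long as $X'$ lies on no curve
of degree $j$, and it is non-increasing afterwards. It is bounded by the
function of the complete intersection, so $\kc(2e-5-j)\le j+1$ for $j\ge0$, and
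$\kc(j)=0$ for $j>2e-5$. It follows that $\kc(j)\ge\kc(2e-5-j)$ for
$0\le j\le e-3$. Hence $X'$ imposes $\sum_{j\le e-3}\kc(j)\ge\frac12\deg X'$
conditions on the space of forms of degree $e-3$, which has dimension
$\frac12e(e-3)+1$.
\end{proof}

\section{Irreducibility}\label{s2}

\subsection{Arbitrary topological types}

\begin{theorem}\label{main}
Let $S_1,\dots,S_r$ be topological singularity types with
\begin{equation}\label{hyp}
\sum_{i=1}^r\beta(S_i)\le\frac{d^2}2 .
\end{equation}
If $V=\Vd$ is non-empty, then it is an irreducible, reduced and unirational
local complete intersection of the expected dimension. A general $C\in V$
satisfies $H^1(\kj_{X^s(C)}(d))=0$, so $V$ is T-smooth at $C$.
\end{theorem}

By Lemma~\ref{beta}(c) and $\beta(A_1)=4$ we obtain:

\begin{corollary}\label{cormu}
The conclusions of Theorem~\ref{main} hold if
$\sum(\mu(S_i)+2)\le d^2/4$, and also if $\sum\mu(S_i)\le d^2/8$.
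\end{corollary}

This contains \cite[Theorem 2]{GLS00} for topological types, because
$4(\mu+2)$ is $12$ for a node and at most $(\tes+2)^2$ for every other type.
For simple singularities this follows from $\mu=\tes$, and for the others from
$9\le\mu\le2\tes$.

The theorem rests on the following estimate, proved in Section~\ref{s4}.

\begin{proposition}\label{key}
Assume \eqref{hyp}, and let $(\kk,C)\in\wt V$ with $\kh\ne0$. Then \eqref{gen}
fails for some reduced plane curve $A$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\M_0\subset\M$ be the open set where $H^1(\kj_X(d))=0$. By
Propositions~\ref{general} and \ref{key}, a very general point of each component
of $\wt V$ lies over $\M_0$. Over $\M_0$ the scheme $I$ is a projective bundle.
Hence $\wt V$ is irreducible and rational, and $V$ is irreducible, unirational
and generically T-smooth. Having the expected dimension, $V$ is a local
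complete intersection. It is therefore Cohen--Macaulay and, being generically
reduced, reduced.
\end{proof}

\subsection{Nodes, cusps and ordinary multiple points}

\begin{corollary}
The conclusions of Theorem~\ref{main} hold for curves with $n$ nodes and $k$
cusps if $8n+16k\le d^2$. They hold for curves with ordinary points of
multiplicities $m_1,\dots,m_r$ if $2\sum m_i^2\le d^2$.
\end{corollary}

\subsection{Comments and examples}
As in \cite[Proposition 3.4]{GLS00}, we prove reducibility by finding components
of different dimensions. Curves whose singular points form a complete
intersection are a familiar source of obstructed families; see \cite{Sh97} and
\cite[Section 4]{GS}.

\begin{proposition}\label{example}
Let $m\ge2$, $p\ge3$ and $a\ge2$ be integers, and let $S$ be the topological
type of $y^m=x^{mp^2}$. Put $d=2mp(p-1)a$ and $r=2p(p-1)a^2$, so that
\[
r\cdot\beta(S)=\frac p{p-1}\cdot\frac{d^2}2 .
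\]
Then $\Vdi(r\cdot S)$ has a component of dimension greater than the expected
one. If $p\ge10$ and $a$ is large, it also has a component of the expected
dimension.
\end{proposition}

For $m=2$ we have
$r(\mu(S)+2)=\frac p{p-1}\bigl(1+\frac1{2p^2}\bigr)\frac{d^2}4$. Letting
$p\to\infty$, we see that the constants in \eqref{new} and \eqref{hyp} are both
optimal.

\begin{proof}
Put $l=p^2$, $e=la$ and $b=2p(p-1)a>e$, so that $d=mb$ and $r=ab$. The type $S$
has $l$ essential points, all free and of multiplicity $m$. Let $A$ be a smooth
curve of degree $a$, and let $B$ be a curve of degree $b$ transversal to $A$.
The curvilinear scheme $\{A^l=B=0\}$ is equivalent to a cluster $\kk\in\M$, and
$\kj_X=(A^l,B)^m$ has the resolution
\begin{equation}\label{resol}
0\to\bigoplus_{j=1}^m\ko\bigl(-je-(m+1-j)b\bigr)\to
\bigoplus_{j=0}^m\ko\bigl(-je-(m-j)b\bigr)\to\kj_X\to0 .
\end{equation}
So $\kj_X(d)$ is globally generated. The corresponding system on $Y$ has no
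base points and has positive self-intersection. By Bertini's theorem its general
member gives a point of $\wt V$. The terms $j=1,2$ on the left of
\eqref{resol} show that
\[
h^1(\kj_X(d))\ge\binom{e-1}2+\binom{2e-b-1}2 .
\]
The cluster determines $A$, by B\'ezout's theorem, and it determines $B$ modulo
$A^l$ up to a scalar. So these clusters form a family of dimension
$\frac12a(a+3)+be-\binom{e-1}2$, whereas $\dim\M=be+ab$. By \eqref{tes}, the
dimension of our family of curves exceeds the expected one by at least
\[
\tfrac12a(a+3)+\binom{2pa-1}2-ab=\tfrac12a(a+3)+pa(2a-3)+1>0 .
\]

For the second assertion let first $m=2$. Then $S=A_{2l-1}$ and
$r\mu(S)<\frac38d^2$. By \cite{SW} (see also \cite[Section 3]{GS}), for a fixed
simple type $S$ the family $\Vdi(r\cdot S)$ has a T-smooth point whenever
$r\mu(S)\le\frac12d^2-O(d)$.

Now let $m\ge3$ and $p\ge10$, and put $a'=\lceil\sqrt{r/l}\,\rceil$. Take $A$
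and $B$ of degrees $a'$ and $la'$ instead, and let $X$ be the part of the scheme
defined by $(A^l,B)^m$ supported at $r$ of the intersection points. By
\eqref{resol} with $e=b=la'$, we have $h^1(\kj_X(j))=0$ for $j\ge(m+1)la'$. For
large $a$,
\[
(m+1)la'=\frac{m+1}m\sqrt{\frac p{2(p-1)}}\;d+O(1)\le d-1 .
\]
Hence $\kj_X(d)$ is globally generated and $h^1(\kj_X(d))=0$. Bertini's theorem
now gives a T-smooth point.
\end{proof}

The optimality concerns criteria valid for all types. We do not claim that the
weight of each individual type is optimal, and for nodes alone no condition is
needed \cite{Ha}. By \eqref{tes}, $\beta\le2(\tes+2)$ for types with smooth
branches, but we do not know whether $\mu$ can be replaced by $\tes$ in
\eqref{new} in general. Analytic types other than the simple ones are not
treated here. Finally, Theorem~\ref{main} gives T-smoothness at the general
curve only, whereas \cite[Theorem 1]{GLS00} gives it at every curve, with the
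weight $(k+1)^2$ for $A_k$.

\section{Polar divisors of two-forms}\label{s3}

From now on we fix $(\kk,C)\in\wt V$ and assume \eqref{hyp}, so that $d\ge3$.
Sums over $q$ run over $\kk$. Put $\epsilon_q=1$ if $m_q=1$, and $\epsilon_q=0$
otherwise. By Lemma~\ref{beta},
\begin{equation}\label{budget}
\sum(m_q^2+\epsilon_q)\le\frac{d^2}2 .
\end{equation}

\subsection{Existence}
Let $P$ be an effective divisor on $Y$ of degree $P\cdot H<d$. Consider the
rational two-forms on $Y$ with poles bounded by $P$. Each restricts to a
rational section of $K_Y|_{\wt C}$, and we let $\Omega(P)$ be the space of those
whose restriction is regular. Since $H^0(K_Y+P-\wt C)=0$, restriction
identifies $\Omega(P)$ with the kernel of
\begin{equation}\label{kernel}
\kh=H^1(K_Y-\wt C)\longrightarrow H^1(K_Y-\wt C+P).
\end{equation}
We call $P$ \emph{polar} if $P\cdot H<(d+3)/2$ and $P$ is the exact divisor of
poles of some non-zero $\omega\in\Omega(P)$.

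\begin{lemma}\label{exist}
Every non-zero $s\in\kh$ lies in $\Omega(P)$ for some polar divisor $P$.
\end{lemma}

\begin{proof}
The class $s$ defines an extension
$0\to\ko(K_Y)\to\ke\to\ko(\wt C)\to0$. Put
$\ke'=\ke\bigl(\sum\lfloor m_q/2\rfloor E_q\bigr)$. Then
$c_1(\ke')=(d-3)H+\sum j_qE_q$ with $j_q\in\{0,1\}$, and
\[
c_2(\ke')=-3d+\sum\Bigl\lfloor\frac{(m_q+1)^2}4\Bigr\rfloor
\le-3d+\frac12\sum(m_q^2+\epsilon_q)\le-3d+\frac{d^2}4 .
\]
The bundle $\kf=(\pi_*\ke')^{\vee\vee}$ on $\P^2$ has $c_1(\kf)=d-3$ and
$\chi(\kf)\ge\chi(\pi_*\ke')\ge\chi(\ke')$. As $j_q(j_q-1)=0$, Riemann--Roch
turns this into $c_2(\kf)\le c_2(\ke')$. Hence
$c_1(\kf)^2-4c_2(\kf)\ge(d+3)^2-d^2>0$.

By the Schwarzenberger--Bogomolov inequality, $\kf$ is not semistable. So $\kf$,
and therefore $\ke$, contains an invertible subsheaf of degree greater than
$(d-3)/2$. For degree reasons this subsheaf of $\ke$ does not lie in
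$\ko(K_Y)$. It thus maps isomorphically onto a subsheaf
$\ko(\wt C-P_0)\subset\ko(\wt C)$, with $P_0$ effective of degree less than
$(d+3)/2$. The extension splits over this subsheaf, so $s\in\Omega(P_0)$ by
\eqref{kernel}. Take for $P$ the divisor of poles of the corresponding form.
\end{proof}

\subsection{Numerical properties}\label{num}
Let $P$ be polar, with form $\omega$, and let $Z\sim K_Y+P$ be the divisor of
zeros of $\omega$. It has no component in common with $P$. Write
\begin{gather*}
P\sim eH-\sum n_qE_q,\qquad D=\pi_*P,\qquad A=D_{\mathrm{red}},\\
e^*=d+3-e,\qquad n_q^*=m_q+1-n_q,\qquad t=d-2e,\qquad
\Delta=\sum n_q(n_q-1).
\end{gather*}
The numerator of $\omega$ in the plane has degree $e-3$, so $e\ge3$. Also
$Z\cdot P=e(e-3)-\Delta$.

Let $\alpha$ and $\zeta$ be the multiplicities at $q$ of the divisors of poles
and zeros of $\omega$ on $Y_q$. Along the exceptional curve of $q$ the form has
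order $\zeta-\alpha+1$, and so $n_q=\min\{\alpha,\zeta+1\}$. Thus $n_q\ge0$, and
\emph{$n_q\ge1$ if and only if $\omega$ has a pole through $q\in Y_q$}. In
particular $n_q\ge1$ for all $q$ on $A$. We call $D$ \emph{singular} at $z_j$ if
it has multiplicity at least $2$ there. If it is not, then $\omega$ has no pole
along any exceptional curve over $z_j$, and $n_q=0$ for all satellites over
$z_j$.

Locally, let $\omega=(v/g)\,dx\wedge dy$, where $g$ is an equation of $P$, and
let $\tilde f$ be an equation of $\wt C$. Regularity on $\wt C$ means that
$v\in(g,\tilde f)$. So $Z$ contains the scheme $\wt C\cap P$, and $\omega$
induces a section of $\ko_P(M)$ with finitely many zeros, where
\[
M=K_Y+P-\wt C\sim-e^*H+\sum n_q^*E_q .
\]
Hence $M\cdot\Gamma\ge0$ whenever $0\le\Gamma\le P$. For
$\Gamma\sim kH-\sum a_qE_q$, and for $\Gamma=P$, this reads
\begin{equation}\label{nef}
\sum a_qn_q^*\ge ke^*,\qquad R:=M\cdot P=\sum n_qn_q^*-ee^*\ge0 .
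\end{equation}

Put
\[
\rho_q=m_q^2+\epsilon_q-2n_qn_q^*=(n_q-1)^2+(n_q^*-1)^2-1+\epsilon_q .
\]
Then $\rho_q\ge0$, since $n_q=n_q^*=1$ forces $m_q=1$. Moreover,
\begin{equation}\label{rho1}
\rho_q\ge(n_q-1)^2+(n_q^*-2)^2\qquad\text{if }n_q^*\ge2 .
\end{equation}
By \eqref{budget} and \eqref{nef},
\begin{equation}\label{rho2}
2\sum\rho_q\le d^2-4(ee^*+R)=t^2-4(R+3e).
\end{equation}
In particular $t^2\ge36$. As $t\ge-2$, we get $t>0$. Finally, let $\Gamma\le P$
be the strict transform of a reduced plane curve. By \eqref{rho1} we have
$n_q^*\le2+\sqrt{\rho_q}$. So \eqref{nef}, \eqref{rho2} and the Cauchy
inequality give
\begin{equation}\label{master}
k(t+e+3)=ke^*<2\sum a_q+t\,\Bigl(\tfrac12\sum a_q^2\Bigr)^{1/2}.
\end{equation}

\subsection{The number of forms with given poles}
Consider the origins at which $A$ is smooth and $D$ is singular. Let $x$ be the
number of those over which $\wt A$ meets $\wt C$. Let $Q$ consist of the
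remaining ones, together with all free points $q$ that have $n_q\ge1$ and do
not lie on $A$. Then
\begin{equation}\label{Phi}
\begin{split}
\Phi&:=\#\{q\text{ free}:n_q\ge1\}+\#\{j:D\text{ is singular at }z_j\}\\
&\phantom{:}=\varphi(A)+\#Q+x .
\end{split}
\end{equation}

\begin{lemma}\label{count}
\textup{(a)} $2\dim\Omega(P)\le2+R+\frac12\Delta$.

\textup{(b)} If $\omega\in\kh(A)$, then
$2\dim\bigl(\Omega(P)\cap\kh(A)\bigr)\le2+R+\frac12\Delta-\#Q$.
\end{lemma}

\begin{proof}
(a) Let $\kn\subset\ko(K_Y+P)$ be the subsheaf of forms with regular
restriction to $\wt C$. It has colength $\wt C\cdot P$ and fits into an exact
sequence
\[
0\to\ko(K_Y)\to\kn\to\ko_P(M)\to0 .
\]
The sheaves $R^1\pi_*\ko(K_Y)$ and $R^1\pi_*\ko_P$ vanish, and $\omega$ gives
an injection $\ko_P\to\ko_P(M)$ with finite cokernel. Hence $R^1\pi_*\kn=0$.
Identifying a form with its numerator, we have $\pi_*\kn=\kj_{X'}(e-3)$ for a
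scheme $X'$ of degree
\[
\chi(\ko_{\P^2}(e-3))-\chi(\kn)=\tfrac12\Delta+\wt C\cdot P
=e(e-3)-R-\tfrac12\Delta .
\]
The sheaf $\pi_*\kn$ contains $\omega$ and all holomorphic forms. So the ideal
of $X'$ contains the numerator and the denominator of $\omega$, and
Lemma~\ref{clifford} applies.

(b) The functionals $\lambda_{q,\xi}$ are defined on the stalks of $\pi_*\kn$.
They vanish on holomorphic forms and satisfy
$\lambda_{q,\xi}(h\eta)=\lambda_{q,h\xi}(\eta)$ for $h$ holomorphic at $q$.
Hence their common kernel, over all motions preserving $A$, is a subsheaf
$\kj_{X''}(e-3)$. It contains $\omega$, so Lemma~\ref{clifford} applies again,
and its space of sections is $\Omega(P)\cap\kh(A)$. It remains to show that
$\deg X''\ge\deg X'+\#Q$.

Let $q\in Q$ lie over the origin $z$. Near $q\in Y_q$, the form $\omega$ has
poles along exactly one smooth curve $\{u=0\}$. This curve is $A$ if $q=z$, and
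the exceptional curve otherwise. In local coordinates $u,w$ we have
$\omega=v\,du\wedge dw/u^\nu$ with $\nu\ge1$ and $u\nmid v$. All motions
$(q,h\,\partial_w)$ preserve $A$. Put $\lambda_q=\lambda_{q,\partial_w}$. Since
$\omega\in\kh(A)$,
\begin{equation}\label{stable}
\lambda_q(h\omega)=0\qquad\text{for every $h$ holomorphic at }q .
\end{equation}

The preimage in $Y_q$ of a small ball around $z$ has $H^1(\ko)=0$, and the germ
$\{v=0\}$ meets the fibre over $z$ at most in $q$. So there is a meromorphic
function $\psi$ near this fibre, holomorphic at all of its points other than
$q$, such that $\psi-u^{\nu-1}/v$ is holomorphic at $q$. Put
$\omega_q=\psi\omega$. At the other points of the fibre this is a holomorphic
multiple of $\omega$, and near $q$
\[
\omega_q=\frac{du\wedge dw}u+h\omega,\qquad h\text{ holomorphic}.
\]
On $Y$, the form $du\wedge dw/u$ has only a simple pole along the strict
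transform of $\{u=0\}$. This curve does not meet $\wt C$ over $q$. For $q=z$
this is the definition of $Q$, and otherwise it holds because $\wt C$ avoids the
double points of the exceptional divisor. Hence $\omega_q\in(\pi_*\kn)_z$.

By \eqref{stable}, $\lambda_q(\omega_q)=-\sum\res(du/u)\ne0$. Now let $q'\in Q$
lie over $z$ and be neither $q$ nor a predecessor of $q$. If $q'$ is not
infinitely near to $q$, then $\psi$ is holomorphic at $q'$. If it is, then $q'$
is free and not on $A$, so it does not lie on the strict transform of
$\{u=0\}$, and $du\wedge dw/u$ is holomorphic at $q'$. In both cases
\eqref{stable}, applied to $q'$, gives $\lambda_{q'}(\omega_q)=0$. The matrix
$(\lambda_{q'}(\omega_q))$ is therefore triangular with non-zero diagonal, and
the $\lambda_q$, $q\in Q$, are linearly independent.
\end{proof}

\section{Proof of Proposition \ref{key}}\label{s4}

In the next four lemmas $P$ is a polar divisor, and we keep the notation of
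Section~\ref{s3}. Write $D=\sum\nu_iA_i$, and let $k'=\sum_{\nu_i\ge2}k_i$.

\begin{lemma}\label{credit}
$c(A)>\binom{k'}2$. In particular, $c(A)>0$.
\end{lemma}

\begin{proof}
Let $A$ have degree $k$ and multiplicities $a_q$. If the claim fails, then
$\sum a_q\le\frac12k(k+3)+\binom{k'}2$ by Lemma~\ref{cA}. As $k'\le k$ and
$k+k'\le e$, this gives
\[
2\sum a_q\le k(e+3),\qquad\sum a_q\le k^2+k .
\]
Since $A$ is reduced, $\sum a_q(a_q-1)\le k(k-1)$, and so $\sum a_q^2\le2k^2$.
The right-hand side of \eqref{master} is then at most $k(e+3)+kt$, a
contradiction.
\end{proof}

\begin{lemma}\label{many}
$2\Phi\ge e^2+9e+3R$.
\end{lemma}

\begin{proof}
Write $\sigma_j=\sigma(S_j)$, and recall that $d>2e$.

\emph{Case 1: $d\le3e$.} We have
$\frac52n_qn_q^*\le\frac52\lfloor(m_q+1)^2/4\rfloor\le m_q^2+1+\frac12\epsilon_q$.
Sum this over the points with $n_q\ge1$. At most $\Phi$ of them are free and at
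most $\sum\sigma_j$ are satellites, while $\sum\epsilon_q\le2\sum\sigma_j$. By
Lemma~\ref{beta}(c),
\[
\tfrac52(ee^*+R)\le\sum m_q^2+2\sum\sigma_j+\Phi\le\tfrac12d^2+\Phi .
\]
Thus $2\Phi\ge e^2+15e+5R+(d-2e)(3e-d)$, which suffices.

\emph{Case 2: $d\ge3e$.} Put $n'_q=\min\{n_q,m_q\}$,
$\Delta'=\sum n_q'(n_q'-1)$ and $\ell=de-\sum m_qn_q'$. Then
$\ell\ge\wt C\cdot P\ge0$. Since $n_q'(m_q+1-n_q')\ge n_qn_q^*$, \eqref{nef}
gives
\begin{equation}\label{Delta}
\Delta'+\ell\le e(e-3)-R .
\end{equation}
For a satellite with $n_q\ge1$ we have
\[
m_qn_q'\le\sqrt{m_q(m_q-1)}\,\sqrt{n_q'(n_q'-1)}+m_q ,
\]
and such satellites lie only over origins where $D$ is singular. By
Lemma~\ref{beta}(a),
\[
de-\ell\le\sum_{q\text{ free}}m_qn_q'
+\sum_{q\text{ satellite}}\sqrt{m_q(m_q-1)}\,\sqrt{n_q'(n_q'-1)}
+\sum_{D\text{ singular at }z_j}\sigma_j\cdot1 .
\]
Apply the Cauchy inequality. The squares of the first factors add up to at most
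$\sum m_q^2+\sum(\sigma_j^2-\sigma_j)\le d^2/2$. The squares of the second
factors add up to at most $\frac32\Delta'+\Phi$, because
$n^2\le\frac32n(n-1)+1$ for every integer $n$. Therefore
\[
\tfrac32\Delta'+\Phi\ge\frac{2(de-\ell)^2}{d^2}\ge2e^2-\frac{4e}d\,\ell
\ge2e^2-\tfrac32\ell ,
\]
and the claim follows from \eqref{Delta}.
\end{proof}

\begin{lemma}\label{rigid}
If $\omega\in\kh(A)$, then $\dim\bigl(\Omega(P)\cap\kh(A)\bigr)<c(A)$.
\end{lemma}

\begin{proof}
Denote this dimension by $h'$. Lemma~\ref{count}(b), \eqref{Phi},
Lemma~\ref{many} and $\Delta=e(e-3)-Z\cdot P$ give
\[
2h'\le2+\varphi(A)-6e+x-\tfrac12Z\cdot P .
\]
The divisor $Z$ meets every component of $P$ non-negatively. It passes through
$\wt C\cap P$, so the components $\wt A_i$ with $\nu_i\ge2$ contribute at least
$2x$ to $Z\cdot P$. If $\nu_i=1$, then
$Z\cdot\wt A_i\ge(K_Y+\wt A_i)\cdot\wt A_i=2g_i-2$. Hence
\[
2h'\le2-3e+\varphi(A)-\sum_{\nu_i=1}\theta_i
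=2-3e+c(A)+\sum_{\nu_i\ge2}\theta_i .
\]
The last sum is at most $\frac12k'(k'+3)$, which is less than $c(A)+2k'$ by
Lemma~\ref{credit}. As $2k'\le e$, we get $h'<c(A)$.
\end{proof}

A polar divisor may move in a linear system. This case needs a separate
estimate.

\begin{lemma}\label{moving}
Let $\Gamma$ be a component of $P$ with $\Gamma^2\ge0$. Then all components of
$P-\Gamma$ have negative self-intersection, and $\dim\Omega(P)<c(\pi(\Gamma))$.
\end{lemma}

\begin{proof}
The curve $\Gamma$ is not exceptional. Let $\pi(\Gamma)$ have degree $k$ and
multiplicities $a_q$, so that $\sum a_q\le\sum a_q^2\le k^2$. By
\eqref{master},
\begin{equation}\label{big}
2k>e+3+\bigl(1-\tfrac1{\sqrt2}\bigr)t .
\end{equation}
So every such component has degree greater than $e/2$, which proves the first
assertion. At the points on $\pi(\Gamma)$ we have $n_q\ge1$, that is,
$n_q^*\le m_q$. Thus \eqref{nef} and \eqref{budget} give $e^*\le d/\sqrt2$,
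whence $t\le\sqrt2\,e$. Now \eqref{big} gives $t\le2k$. Put $R'=R+3e$. By
\eqref{rho2}, $4R'\le t^2$, and so $R'\le k^2$.

Let $y_q=n_q^*-2+\frac12(n_q-1)$. We claim that $(y_q)_+^2\le\frac54\rho_q$. For
$n_q^*\ge2$ this follows from \eqref{rho1}. For $n_q^*\le1$ it follows from
$y_q\le\frac12(n_q-1)-1$ and $\rho_q\ge\max\{0,(n_q-1)^2-1\}$. Using
\eqref{rho2} and the Cauchy inequality twice, we find
\[
\sum a_qy_q\le k\sqrt{\tfrac58}\,\sqrt{t^2-4R'}
\le k\Bigl(t-\sqrt{\tfrac38}\,\sqrt{4R'}\Bigr)\le kt-R' .
\]
By \eqref{nef}, it follows that
\[
2\sum a_q-\tfrac12\sum a_q(n_q-1)=\sum a_q(n_q^*-y_q)\ge k(e+3)+R' .
\]
The inequality $Z\cdot(P-\Gamma)\ge0$ says that
$\sum a_q(n_q-1)\ge\Delta-(e-3)(e-k)$. With Lemma~\ref{cA} and \eqref{big} we
obtain
\[
2c(\pi(\Gamma))\ge R'+\tfrac12\Delta+(e-k)\bigl(k-\tfrac{e-3}2\bigr)
\ge3e+R+\tfrac12\Delta .
\]
By Lemma~\ref{count}(a) this exceeds $2\dim\Omega(P)$.
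\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Suppose that $h=\dim\kh>0$ and that \eqref{gen} holds for all reduced curves.

\emph{Step 1. We have $\kh=\Omega(P_0)$ for a single polar divisor $P_0$.}

By Lemma~\ref{exist}, $\kh$ is the union of the spaces $\Omega(P)$ with $P$
polar. If $P$ has a component $\Gamma$ with $\Gamma^2\ge0$, then
Lemma~\ref{moving} and \eqref{gen} give
\[
\dim\Omega(P)<h-\dim|\Gamma| .
\]
Fix $P-\Gamma$ and the class of $\Gamma$. The map \eqref{kernel} depends
linearly on the equation of $\Gamma$, so the union of the corresponding spaces
$\Omega(P)$ lies in a subvariety of $\kh$ of dimension less than $h$.

The surface $Y$ carries only countably many divisor classes, and only countably
many irreducible curves of negative self-intersection. Hence $\kh$ is covered
by countably many proper subvarieties, together with the countably many spaces
$\Omega(P)$ for which all components of $P$ are negative. As $\C$ is
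uncountable, one of the latter equals $\kh$.

\emph{Step 2.} Let $U\subset\kh=\Omega(P_0)$ be a non-zero subspace. The
divisor of poles $P(U)$ of a general form in $U$ is polar, and
$U\subset\Omega(P(U))$. Let $A(U)=(\pi_*P(U))_{\mathrm{red}}$. Define
\[
U_0=\kh,\qquad U_{j+1}=\kh(A(U_j))\quad\text{as long as }U_j\ne0 .
\]
Both $U\mapsto A(U)$ and $A\mapsto\kh(A)$ preserve inclusions, so this sequence
decreases. Hence there is a $j$ with $U_j\ne0$ such that $U_{j+1}=0$ or
$U_{j+1}=U_j$. Put $P=P(U_j)$ and $A=A(U_j)$.

In the first case, $\dim\kh(A)=0<c(A)$ by Lemma~\ref{credit}. In the second
case, $\kh(A)=U_j$ lies in $\Omega(P)$ and contains a form with divisor of poles
$P$, so $\dim\kh(A)<c(A)$ by Lemma~\ref{rigid}. Both cases contradict
\eqref{gen}.
\end{proof}

\begin{thebibliography}{GLS00}

\bibitem[AC]{AC} E.~Arbarello, M.~Cornalba, \emph{Footnotes to a paper of
Beniamino Segre}, Math. Ann. \textbf{256} (1981), 341--362.

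\bibitem[Ba]{Ba} D.~Barkats, \emph{Irr\'eductibilit\'e des vari\'et\'es des
courbes planes \`a n\oe uds et \`a cusps}, preprint, Univ. de
Nice--Sophia-Antipolis, 1993.

\bibitem[ChS]{ChS} L.~Chiantini, E.~Sernesi, \emph{Nodal curves on surfaces of
general type}, Math. Ann. \textbf{307} (1997), 41--56.

\bibitem[GL]{GL} G.-M.~Greuel, C.~Lossen, \emph{Equianalytic and equisingular
families of curves on surfaces}, Manuscripta Math. \textbf{91} (1996),
323--342.

\bibitem[GLS97]{GLS97} G.-M.~Greuel, C.~Lossen, E.~Shustin, \emph{New
asymptotics in the geometry of equisingular families of curves}, Internat.
Math. Res. Notices (1997), no.~13, 595--611.

\bibitem[GLS00]{GLS00} G.-M.~Greuel, C.~Lossen, E.~Shustin, \emph{Castelnuovo
function, zero-dimensional schemes and singular plane curves}, J. Algebraic
Geom. \textbf{9} (2000), 663--710; numbering as in arXiv:math/9903179.

\bibitem[GLS06]{GLS06} G.-M.~Greuel, C.~Lossen, E.~Shustin, \emph{Equisingular
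families of projective curves}, in: Global aspects of complex geometry,
Springer, 2006; arXiv:math/0612310.

\bibitem[GS]{GS} G.-M.~Greuel, E.~Shustin, \emph{Plane algebraic curves with
prescribed singularities}, arXiv:2008.02640.

\bibitem[Ha]{Ha} J.~Harris, \emph{On the Severi problem}, Invent. Math.
\textbf{84} (1986), 445--461.

\bibitem[Ke]{Ke} T.~Keilen, \emph{Irreducibility of equisingular families of
curves -- improved conditions}, Comm. Algebra \textbf{33} (2005);
arXiv:math/0212090.

\bibitem[KP99]{KP99} S.~Kleiman, R.~Piene, \emph{Enumerating singular curves on
surfaces}, Contemp. Math. \textbf{241} (1999), 209--238; arXiv:math/9903192.

\bibitem[KP11]{KP11} S.~Kleiman, R.~Piene, \emph{Enriques diagrams, arbitrarily
near points, and Hilbert schemes} (with an appendix by I.~Tyomkin), Rend.
Lincei Mat. Appl. \textbf{22} (2011); arXiv:0905.2169.

\bibitem[Re]{Re} I.~Reider, \emph{Vector bundles of rank $2$ and linear systems
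on algebraic surfaces}, Ann. of Math. \textbf{127} (1988), 309--316.

\bibitem[Sh96]{Sh96} E.~Shustin, \emph{Geometry of equisingular families of
plane algebraic curves}, J. Algebraic Geom. \textbf{5} (1996), 209--234.

\bibitem[Sh97]{Sh97} E.~Shustin, \emph{Smoothness of equisingular families of
plane algebraic curves}, Internat. Math. Res. Notices (1997), no.~2, 67--82.

\bibitem[SW]{SW} E.~Shustin, E.~Westenberger, \emph{Projective hypersurfaces
with many singularities of prescribed types}, J. London Math. Soc. (2)
\textbf{70} (2004), 609--624.

\bibitem[Xu]{Xu} G.~Xu, \emph{Curves in $\P^2$ and symplectic packings}, Math.
Ann. \textbf{299} (1994), 609--613.

\bibitem[Za]{Za} O.~Zariski, \emph{Dimension-theoretic characterization of
maximal irreducible algebraic systems of plane nodal curves of a given order
$n$ and with a given number $d$ of nodes}, Amer. J. Math. \textbf{104} (1982),
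209--226.

\end{thebibliography}

\end{document}
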